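# On commutators of integral transformations

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd $n\ge 69$, every element of $\mathrm{SL}_n(\mathbb Z)$ is a commutator. For even $n\ge 68$ the same holds for every element that is not congruent, modulo any integer, to a scalar matrix other than the identity.

## Introduction

Two linear transformations over a field $K$ are conjugate precisely when they define isomorphic $K[X]$-modules. Springer's thesis [14] builds the classification of conjugacy classes in $\mathrm{GL}_n(K)$ and $\mathrm{Sp}_n(K)$ on this principle. The principle also governs commutators, since $g$ is a commutator exactly when some $z$ is conjugate to $gz$. Over a field, the elements of $\mathrm{SL}_n(K)$ are commutators with few exceptions (Shoda [13], R. C. Thompson [15]).

Here we treat the same question over $\mathbb Z$. The modules then have a further invariant, an ideal class [10], which has to be controlled. The result is as follows (see section 9).

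> *Let $n\ge 68$ and $g\in \mathrm{SL}_n(\mathbb Z)$. If $n$ is even, assume that $g$ is not congruent, modulo any integer, to a scalar matrix other than the identity. Then $g$ is a commutator of two elements of $\mathrm{SL}_n(\mathbb Z)$.*

It follows from the work of Carter and Keller [4] that for $n\ge3$ every element of $\mathrm{SL}_n(\mathbb Z)$ is a product of boundedly many commutators. Newman [11] obtained the bound $O(\log n)$. Dennis and Vaserstein [6] obtained the bound six for large $n$, and showed that there is no bound over $\mathbb C[t]$. Avni and Meiri [2] treated arbitrary words. Whether one commutator suffices is a question of Shalev (see [12], [1]). To our knowledge it had not been answered for any $n\ge3$. We answer it for all odd $n\ge69$. We do not settle it for even $n$ or for small $n$.

The proof borrows from several sources. Its first step resembles that of Laffey and Reams [9] for additive commutators. Characteristic polynomials are prescribed by perturbations of rank one, as in pole assignment [17] and in [16]. The use of primitive roots to bound division chains goes back to Cooke and Weinberger [5]. The primitive roots are found unconditionally by the method of Gupta and Murty [7] and Heath-Brown [8], and a sign is adjusted at the real place, as in [3].

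## 1. Preliminaries.

Put $E=\mathbb Z^n$ and $R=\mathbb Z[X]$, with $n\ge68$. We write $[y,z]=yzy^{-1}z^{-1}$. For an endomorphism $z$ of $E$, let $\chi_z$ be its characteristic polynomial and $E_z$ the $R$-module $E$ on which $X$ acts as $z$. To prove that $g$ is a commutator, it suffices to find $z\in\mathrm{SL}_n(\mathbb Z)$ and an isomorphism $E_{gz}\to E_z$ of determinant $1$.

We first dispose of a degenerate case.

> *If $g\in\mathrm{SL}_n(\mathbb Z)$ and $g-c$ has rank at most $1$ for some complex number $c$, then $g$ is a commutator.*

Here $c=\pm1$, and $g$ is conjugate under $\mathrm{GL}_n(\mathbb Z)$ to $\begin{pmatrix}c1_{n-1}&v\\0&c^{n-1}\end{pmatrix}$. Only the greatest common divisor $b$ of the entries of $v$ matters. If $c=1$ we get the elementary matrix $e_{12}(b)=[e_{13}(b),e_{32}(1)]$.

Let $c=-1$. Any two of $A=\mathrm{diag}(1,-1)$, $S=\begin{pmatrix}0&1\\1&0\end{pmatrix}$ and $J=AS$ anticommute. Hence
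$$-1_4=[A\oplus A,\ S\oplus S],\qquad -1_6=[A\oplus A\oplus J,\ S\oplus J\oplus S].$$
So $-1_m$ is a commutator in $\mathrm{SL}_m(\mathbb Z)$ for all even $m\ge4$, and it is enough to treat the sizes $3$ and $8$. In size $3$, the commutator of $-\begin{pmatrix}A&(b,0)^t\\0&1\end{pmatrix}$ and $-(S\oplus1)$ has the required form, with $v=(b,b)^t$. In size $8$, write $e_{12}(b)=[y,z]$ in $\mathrm{SL}_4(\mathbb Z)$. Then the commutator of $\begin{pmatrix}0&y\\1&0\end{pmatrix}$ and $z\oplus(-z)$ is $-e_{12}(b)$.

We shall also use the following familiar fact. Let $\mathcal W$ be a closed subscheme of an affine space over $\mathbb Z$. Call an integral point *good at $p$* if its reduction modulo the prime $p$ does not lie in $\mathcal W$.

> *Suppose that $\mathcal W_{\mathbb Q}$ has codimension at least $2$, and that for every prime there is a point good at that prime. Then the points that are good at all primes are Zariski dense.*

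Take an integral point $v_0$ outside $\mathcal W_{\mathbb Q}$ and outside a given hypersurface. It is good at all but finitely many primes. Choose $v_1\neq v_0$ good at the remaining primes and such that the line $v_0+s(v_1-v_0)$ misses $\mathcal W$ over $\overline{\mathbb Q}$. This is possible because congruence classes are Zariski dense. The line meets $\mathcal W$ modulo only finitely many primes, and at each of them $s=0$ or $s=1$ is good. The Chinese remainder theorem gives infinitely many $s$ that are good everywhere. Only finitely many of these points lie on the hypersurface.

## 2. A family of transformations with prescribed characteristic polynomial.

From now on $g-c$ has rank at least $2$ for every $c$. Write
$$g=\omega+Nh,$$
where $N\ge1$ is the largest integer modulo which $g$ is scalar. Then $h$ is not scalar modulo any prime, and $\omega^n\equiv1\pmod N$.

Put $N_0=\gcd(N,\omega-1)$, $Q=N/N_0$ and $\omega-1=N_0k$. The integer $k$ is prime to $Q$, and adding $N$ to $\omega$ adds $Q$ to $k$. We may therefore take $k$ positive and prime to $N$. Then
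$$Q(\omega-1)=Nk,\qquad Q\mid 1+\omega+\dots+\omega^{n-1}.\tag1$$
The hypothesis of the theorem says that **$n$ is odd or $Q=1$**. We assume this throughout.

By section 1 there is $e\in E$ such that $e$ and $w=he$ are independent modulo every prime. Indeed, over $\overline{\mathbb Q}$ the excluded vectors form the eigenspaces of $g$, which have codimension at least $2$. If some $g-c$ has rank $2$, we also take $e$ outside the rational span of its image.

Put $W=\mathbb Ze+\mathbb Zw$. Since $ge=\omega e+Nw$, we have $g^{-1}W=\mathbb Ze+\mathbb Zw'$, where
$$gw'=\alpha e+\delta w,\qquad \omega\delta-N\alpha=1.\tag2$$
Let $V=E/\mathbb Ze$ and $U=E/W$. Let $\pi:V\to U$ be induced by $g$, and $\pi':V\to U$ by the identity. Both maps are surjective, with kernels $\mathbb Zw'$ and $\mathbb Zw$. They are not proportional, by the choice of $e$.

Fix an orientation of $V$. A *frame* is a basis $c_1,\dots,c_{n-1}$ of $V$ of determinant $1$ with $c_1=w'$. To a frame belongs the map $\rho:V\to U$ given by
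$$\rho c_i=\pi c_{i+1}\quad(i<n-1),\qquad \rho c_{n-1}=0.$$
We put
$$\kappa=\sum_i c_iX^{n-1-i},\qquad C=U[X]/(X\pi'-\rho)V[X].$$

Lift the frame to $E$, keeping $c_1=w'$, and put $c_n=0$. For linear forms $\xi,\eta$ on $V$, define $z$ and $x$ by
$$ze=e,\qquad zc_i=c_{i+1}+\xi(c_i)e+\eta(c_i)w',\qquad x=gz.$$
One has $(X-z)\kappa=(X^{n-1}-\eta(\kappa))w'-\xi(\kappa)e$. Consequently
$$\chi_z=(X-1)f,\qquad f(z)w'=te,\qquad\text{where } f=X^{n-1}-\eta(\kappa),\quad t=\xi(\kappa(1)).\tag3$$

To compute $\chi_x$, identify $V$ with a complement of $\mathbb Ze$ containing $w$. Then $x=\begin{pmatrix}\omega&\lambda\\Nw&x_1\end{pmatrix}$, and
$$\chi_x=(X-\omega)\chi_{x_1}-N\lambda(\kappa'),\qquad \kappa'=\mathrm{adj}(X-x_1)w.$$
The map $V\to U$ induced by $x$ is $\rho$. Up to sign, the coordinates of $\kappa'$ are therefore the maximal minors of $X\pi'-\rho$. In particular they do not depend on $\xi,\eta$, and they annihilate $C$.

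Let $T$ be the map $\xi\mapsto\xi(\kappa')$ from linear forms on $V$ to polynomials of degree at most $n-2$. The forms $\xi,\eta$ contribute $w\otimes(N\xi+\delta\eta)$ to $x_1$, and $\omega\xi+\alpha\eta$ to $\lambda$. Using (2) we find
$$\chi_x=\chi_0-NX\,T\xi-(\delta X-1)\,T\eta,\tag4$$
with $\chi_0$ independent of $\xi,\eta$. Since $\det g=1$, the constant terms of $\chi_x$ and $\chi_z$ always agree.

Further,
$$C=E_x/(Re+Rw)=V/\mathbb Z[x_1]w,$$
and the coefficients of $\kappa'$ span $\mathbb Z[x_1]w$. Thus over a field the corank of $T$ is $\dim C$. Over $\mathbb Z$, if $C\cong R/(a_1,X-\theta)$ with $a_1>0$, the image of $T$ has index $a_1$. It then consists of all polynomials of degree at most $n-2$ in the ideal $(a_1,X-\theta)$.

> *Let $C\cong R/(a_1,X-\theta)$, with $a_1>0$ prime to $N\theta$. Let $F=(X-1)f\in R$ be monic of degree $n$, with*
> $$F(0)=(-1)^n,\qquad F\equiv X^n-1\pmod Q,\qquad F(\theta)\equiv0\pmod{a_1}.\tag5$$
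> *Then there is exactly one pair $\xi,\eta$ for which $\chi_z=\chi_x=F$.*

By (3), $f$ determines $\eta$. Take $\xi=0$ for the moment. We have $x\equiv\omega z\pmod N$. The coefficients of $X,\dots,X^{n-1}$ in $F$ are divisible by $Q$, and $\omega^n\equiv1\pmod N$. So (1) gives $\chi_x\equiv F\pmod N$. The difference $\chi_x-F$ also vanishes at $0$, and at $\theta$ modulo $a_1$. Hence $(\chi_x-F)/(NX)$ lies in the image of $T$, and (4) gives the assertion.

Over $\mathbb Q$, when $T$ is invertible, the same equations define $t$ as an affine function of the monic polynomial $f$. We denote its linear part by $L$. For a polynomial $r$ of degree at most $n-2$ we thus have $L(r)=\xi(\kappa(1))$, where
$$\eta(\kappa)=-r,\qquad NX\,T\xi=-(X-1)r-(\delta X-1)T\eta.\tag6$$

## 3. Frames over a field.

In this section $\pi,\pi':V\to U$ are any two surjections of vector spaces over a field $K$, with $\dim V=\dim U+1\ge2$. A volume form on $V$ and a generator $c_1$ of $\ker\pi$ are given. Frames, $\rho$, $\kappa$ and $C$ are defined as before.

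Since $\pi'$ is surjective, $U$ maps onto $C$. Since $\rho$ is surjective, $X$ acts invertibly on $C$. Let $\psi:V\to C$ be the composite of $\pi'$ with $U\to C$.

> *(a) There is a frame with $C=0$.*
>
> *(b) If $K$ is algebraically closed and $\pi,\pi'$ are not proportional, there is a frame with $\dim C=1$ and $\psi(\kappa(1))\ne0$.*

For $\dim U\ge2$ we use two ways of lowering the dimension.

I) Suppose $\pi'c_1=0$. Choose $c_2\notin Kc_1$ and pass to $V/Kc_1\to U/K\pi c_2$, with first vector $c_2$. A frame of the quotient, lifted and preceded by $c_1$, is a frame of $V$. Here $(X\pi'-\rho)c_1=-\pi c_2$.

II) Suppose $\pi v$ and $\pi'v$ are nonzero and proportional. Pass to $V/Kv\to U/K\pi v$, with first vector $c_1$. A frame of the quotient, lifted and followed by $v$, is a frame of $V$. Here $(X\pi'-\rho)v=X\pi'v$.

In both cases the quotient carries the induced volume form, and the line removed from $U$ maps to zero in $C$. So $C$ is unchanged. The vector removed from $V$ is killed by $\psi$, so $\psi(\kappa(1))=\psi(\sum c_i)$ is unchanged too.

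To prove (a), take $v\neq0$ with $\pi v=\pi'v$. Apply I) if $\pi v=0$, and II) otherwise. Repeating this, we reach $\dim U=1$. A frame is then a pair $c_1,c_2$, and $c_2$ may be changed by a multiple of $c_1$. We can therefore arrange $\pi'c_2\ne0$, which gives $C=0$.

To prove (b), suppose first that $\pi'c_1=0$. Then $\pi'=\gamma\pi$ with $\gamma$ not scalar. Apply I), taking for $\pi c_2$ a vector that is not an eigenvector of $\gamma$. We may thus assume $\pi'c_1\ne0$.

Let $c^*$ span $\ker\pi'$, and choose a linear form $\varphi$ on $U$ with $\varphi\pi'c_1\ne0$ and $\varphi\pi c^*\ne0$. Both $\pi$ and $\pi'$ map $\ker\varphi\pi\cap\ker\varphi\pi'$ isomorphically onto $\ker\varphi$. If $\dim U\ge2$, the first of these spaces therefore contains a vector $v$ as in II). The condition $\pi'c_1\ne0$ survives the reduction, because $\varphi$ passes to the quotient. When $\dim U=1$, choose $c_2$ with $\pi'c_2=0$. Then $\dim C=1$ and $\psi(c_1+c_2)\ne0$.

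## 4. The choice of an integral frame.

Write $n=d+3j+2$ with $d\in\{60,61,62\}$ and $j\ge2$. Put
$$D=X(X-1)(X-\omega),\quad Y=1+QD,\quad Z=(X-1)Y,\quad P_0=X^d+QZ.$$

> *There is an integral frame for which $C\cong R/(a_1,X-\theta)$, where $a_1>0$ is prime to $N\omega(\omega-1)\theta(\theta-1)(\theta-\omega)$, and for which $L(DYP_0)\ne0$.*

We begin over $\overline{\mathbb Q}$, and put $m=n-2$. For arbitrary $\rho\in\mathrm{Hom}(V,U)$, form the vector of signed maximal minors of $X\pi-\rho$, normalized to have leading coefficient $c_1$. Let $\Delta(\rho)$ be the determinant of its coefficients. Taking these coefficients identifies the hypersurface $\Delta=1$ with the variety of frames. If $\rho$ is not surjective, then $\Delta(\rho)=0$.

Consider two kinds of subsets of $\mathrm{Hom}(V,U)$.

The condition $\dim C\ge2$ means that $\Phi\rho=A\Phi\pi'$ for some surjection $\Phi$ of $U$ onto a plane and some endomorphism $A$ of that plane. These $\rho$ form an irreducible set of codimension at least $2(m+1)-2(m-2)-4=2$.

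For a fixed number $\gamma$, the condition $C/(X-\gamma)C\neq0$ means that $\varphi\rho=\gamma\varphi\pi'$ for some linear form $\varphi\ne0$. These $\rho$ form an irreducible set of codimension at least $(m+1)-(m-1)=2$.

Each of these sets contains maps that are not surjective, so it is not contained in $\Delta=1$. Hence each has codimension at least $2$ in the variety of frames.

Next put $r=DYP_0$. By (6), $\det T\cdot L(r)$ is a polynomial function of the frame. We show that it is not zero.

By (b) of section 3, the frames with $\dim C=1$ and $\psi(\kappa(1))\ne0$ form a nonempty open part of the hypersurface $\det T=0$. By the codimension estimate, one of them has $C=\overline{\mathbb Q}[X]/(X-\theta)$ with $r(\theta)\ne0$. For this frame the image of $T$ consists of the polynomials vanishing at $\theta$. Its kernel is spanned by $\psi$, since $(X\pi'-\rho)\kappa'=0$ gives $(X-\theta)\psi(\kappa')=0$. The right side of the second equation (6) does not vanish at $\theta$. Dividing it by $NX$ and applying $\mathrm{adj}\,T$, we get a nonzero multiple of $\psi$. So the polynomial function is nonzero at this frame.

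We now return to $\mathbb Z$. The frames form a principal homogeneous space under the stabilizer $\Gamma$ of $c_1$ in $\mathrm{SL}(V)$. By Gaussian elimination, a fixed product $\mu(s)$ of elementary matrices with variable entries maps an affine space onto $\Gamma$ over every field. The map $\mu$ is flat on a dense open set $\Omega$. Under $(s,s')\mapsto\mu(s)\mu(s')$, a set of codimension at least $2$ has an inverse image of codimension at least $2$. This is clear where $s$ or $s'$ lies in $\Omega$, and the remaining pairs have codimension at least $2$ themselves.

Apply section 1 to this parametrization. Exclude, modulo every prime, the frames with $\dim C\ge2$, with $C/(X-1)C\ne0$, or with $C/(X-\omega)C\ne0$. Modulo the primes dividing $N\omega(\omega-1)$, exclude all frames with $C\ne0$. Good points exist at every prime by (a) of section 3.

We obtain an integral frame that avoids all these conditions and has $\det T\ne0$ and $L(r)\ne0$. The group $C$ is then finite and cyclic, and $X$, $X-1$, $X-\omega$ act invertibly on it. This proves the assertion. The frame is fixed from now on.

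## 5. An auxiliary result on primitive roots.

We use the following consequence of Heath-Brown [8, Lemma 1]. Let $u,v$ be coprime integers with $16\mid v$ and $\gcd(u-1,v)=2$. Then there is $\vartheta>1/4$ such that there are $\gg y/(\log y)^2$ primes $l\le y$ with $l\equiv u\pmod v$ for which every prime factor of $(l-1)/2$ is at least $((l-1)/2)^{\vartheta}$.

> *Let $A,A'$ be nonzero coprime integers, and let $m\ge1$ be such that $A+A'$ is prime to $2m$. Let $a$ be prime to $2AA'm$, and let $c$ be prime to $a$. Then there are integers $\beta_1,\dots,\beta_5\equiv1\pmod m$ such that*
> $$b=A\beta_1\cdots\beta_5+A'$$
> *is congruent to $c$ modulo $a$, and $\beta_1,\dots,\beta_4$ generate $(\mathbb Z/b)^\times$.*

Changing the signs of $A,A',c$ if necessary, we assume $A'>0$. We may also assume $16AA'\mid m$. Put $m'=|Aam|$. Choose a prime $p_1>m'$ with
$$p_1\equiv A+A'\pmod{Am},\qquad p_1\equiv c\pmod a.$$
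Next choose $\beta_1,\dots,\beta_4\equiv1\pmod m$ whose absolute values are distinct primes larger than $p_1+A'$. We require that $\beta_1<0$, that $\beta_1,\beta_2,\beta_3\equiv1\pmod{p_1}$, and that $\beta_4$ be a primitive root modulo $p_1$. All this is possible by Dirichlet's theorem.

Consider the primes $l$ with
$$l\equiv-1\pmod{m'},\qquad -p_1l\equiv A'\pmod{\beta_1\beta_2\beta_3\beta_4}.$$
The quoted result applies to this progression. For each such $l$, the number $b=-p_1l$ has the stated form and is congruent to $c$ modulo $a$.

Since $\beta_1$ is negative and congruent to $1$ modulo $8A'p_1$, quadratic reciprocity gives
$$\Big(\frac{\beta_1}{l}\Big)=\Big(\frac{l}{|\beta_1|}\Big)=\Big(\frac{-A'p_1}{|\beta_1|}\Big)=-1.$$
So the subgroup of $(\mathbb Z/l)^\times$ generated by $\beta_1,\beta_2,\beta_3$ has odd index.

Let $l\le y$ be one of the primes supplied by the quoted result. If this subgroup is proper, its order is at most $y_1=2y^{1-\vartheta}$. Then $l$ divides the numerator of a nonzero number $\beta_1^{e_1}\beta_2^{e_2}\beta_3^{e_3}-1$ with all $|e_i|\le y_1^{1/3}$. There are $O(y_1)$ such numerators, each with $O(y_1^{1/3})$ prime factors. As $\frac43(1-\vartheta)<1$, the subgroup is the whole group for some $l\neq p_1$. For this $l$, the numbers $\beta_1,\dots,\beta_4$ generate $(\mathbb Z/p_1)^\times\times(\mathbb Z/l)^\times$.

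## 6. A residue class ring with many units.

> *Let $a$ be prime to $Q\omega(\omega-1)$, and let $p_0$ be a prime not dividing $aP_0(\omega)$. There is a monic $P\in R$ of degree $d$ with the following properties.*
>
> *(a) $P\equiv X^d$ modulo $Q$ and modulo $Z$, and $P\equiv P_0\pmod{p_0}$.*
>
> *(b) $P(0)=Qb_0$ and $P(\omega)=b_1$, where $b_0,b_1$ are prime to $Q\omega(\omega-1)$ and lie in prescribed invertible classes modulo $a$.*
>
> *(c) Every element of $(\mathbb Z/b_0)^\times\times(\mathbb Z/b_1)^\times$ is of the form $(\nu(0),\nu(\omega))$, where $\nu\in R$ has degree less than $d$, is congruent to $1$ modulo $Q^2$, and is a unit modulo $P$.*

Put $B=Q^3(\omega-1)p_0$. Note that $Z$ has degree $4$, with $Z(0)=-1$ and $Z(\omega)=\omega-1$.

Let $i\ge6$, and let $\beta,\beta'$ be integers with $\beta'\equiv1\pmod{B(\omega-1)}$. There is a monic polynomial
$$\varepsilon=X^i+BZs,\qquad s\in R,\quad \deg s\le1,$$
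with $\varepsilon(0)=B\omega\beta$ and $\varepsilon(\omega)=\omega^i\beta'$. Indeed, the values required of $s$ at $0$ and $\omega$ are both multiples of $\omega$. We say that $\varepsilon$ has *type* $(\beta,\beta')$.

Apply section 5 twice, with $m=1$ and with $m=B(\omega-1)$, to obtain
$$b_0=\frac{(B\omega)^{10}}{Q}\,\beta_1\cdots\beta_5-1,\qquad b_1=\omega^d\beta'_1\cdots\beta'_5+Q(\omega-1)$$
in the prescribed classes. Let $\varepsilon_0,\dots,\varepsilon_8$ have degree $6$ and the types
$$(1,1),\quad(\beta_1,1),\dots,(\beta_4,1),\quad(1,\beta'_1),\dots,(1,\beta'_4).$$
Let $\varepsilon_9$ have degree $d-54$ and type $(\beta_5,\beta_5')$. Then
$$P=\varepsilon_0\varepsilon_1\cdots\varepsilon_9+QZ$$
satisfies (a) and (b).

Since $P\equiv X^d\pmod Z$ and $Z(0)=-1$, the element $Z$ is a unit of $R/(P)$. So every $\varepsilon_i$ divides $Q$ in this ring, and is not a zero divisor. For $1\le i\le8$ we have $\varepsilon_i\equiv\varepsilon_0\pmod{Q^3}$. Hence $\varepsilon_i/\varepsilon_0$ and its inverse both lie in $1+Q^2\,(R/(P))$. The values of these eight units at $0$ and $\omega$, modulo $b_0$ and $b_1$, are the types of the $\varepsilon_i$. They generate the group in (c).

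## 7. Construction of the characteristic polynomial.

Take
$$f_*=X^{n-1}+\dots+X+(-1)^{n-1}+Qs_*X,\qquad F_*=(X-1)f_*,$$
with $s_*\in\mathbb Z$. Since $n$ is odd or $Q=1$, we have $F_*\equiv X^n-1\pmod Q$. By (1), $a_2=f_*(\omega)/Q$ is an integer. As $s_*$ varies, $a_2$ runs through an invertible class modulo $\omega$. Choose $s_*$ so that $a_2$ is prime to $a_1k$ and
$$a=a_1a_2\equiv1\pmod{N^2}.$$
Then $a$ is prime to $N\omega(\omega-1)$. So far $\theta$ was fixed only modulo $a_1$. We now also require $\theta\equiv\omega\pmod{a_2}$.

Since $a\equiv1\pmod{Q^2}$, there are integers $c,\gamma$ with $Q\mid c$ and $cQ^j+a+a\gamma Q^2=1$. Put
$$H_1=X^{n-d}+\gamma QX^{n-d-3}Y,\qquad H=c(X-1)(X-\theta)Y^j+aH_1.$$
Then $H$ is monic of degree $n-d$ and congruent to $X^{n-d}$ modulo $Q$, and $c$ is prime to $a$.

The number $H(0)$ is a unit modulo $a$. Both $H(\omega)$ and $F_*(\omega)=Nka_2$ are units modulo $a_1$ and vanish modulo $a_2$. We can therefore prescribe $b_0,b_1$ in section 6 so that
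$$PH\equiv F_*\pmod a\qquad\text{at }X=0,\ 1,\ \omega.\tag7$$
For $p_0$ we take a prime so large that the values of $L$ on integral polynomials are $p_0$-integral and $L(DYP_0)$ is a $p_0$-adic unit. Then
$$L(DYP)\ne0.\tag8$$

Choose $\nu_0$ as in (c) of section 6, with
$$a\nu_0(0)\equiv-F_*(0)\pmod{b_0},\qquad a\nu_0(\omega)\equiv-F_*(\omega)\pmod{b_1}.\tag9$$
We claim that $G=PH-aY\nu_0-F_*$ is divisible by $aQP$ in $R/(D)$. It suffices to check this over each $\mathbb Z_p$. Recall that $Y\equiv1\pmod D$ and $P(1)=1$.

- If $p\mid Q$, the ring is the product of $\mathbb Z_p$ (at $X=0$) and $\mathbb Z_p[X]/((X-1)(X-\omega))$. In the second factor $P$ is a unit and $Q$ divides $G$. In the first factor we need $Q^2\mid G(0)$. This holds because $P(0)H(0)\equiv0$ and $a\nu_0(0)\equiv1$ modulo $Q^2$, while $F_*(0)=-1$.
- If $p\nmid Q$ and $p\mid\omega(\omega-1)$, then $aQP$ is a unit.
- Otherwise the ring is $\mathbb Z_p^3$, by evaluation at $0,1,\omega$. The claim follows from (7) if $p\mid a$, and from (9) if $p\nmid a$.

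Write $G\equiv aQPs_0\pmod D$ with $\deg s_0\le2$. For integers $s,s'$ put
$$\nu=\nu_0+QP\big(s_0+sD+s'(X-1)D\big),\qquad F=PH-aY\nu.\tag{10}$$
As $\deg Y\nu\le d+7<n$, the polynomial $F$ is monic of degree $n$. It is congruent to $F_*$ modulo $D$, and it satisfies (5). In particular $F=(X-1)f$ with $f(\omega)=Qa_2$.

From the definition of $H$ we get
$$f=c(X-\theta)PY^j+aq,\qquad (X-1)q=PH_1-Y\nu,\tag{11}$$
with $q\in R$. The polynomial $PH_1-Y\nu$ is a unit modulo $P$, because $Y$ and $\nu$ are. Modulo $Y$ it is congruent to $X^n$, which is again a unit. Hence there are $p',q'\in R$ with $p'PY^j+q'q=1$.

Put $u=p'a-q'c(X-\theta)$. By (11), in $R/(f)$ we have
$$PY^ju=a,\qquad qu=-c(X-\theta).$$
Since $P(1)=Y(1)=1$, this yields:

> *For all $s,s'$, the polynomial $F=(X-1)f$ of (10) satisfies (5). The ideal $(a,X-\theta)$ of $R/(f)$ has index $|a|$. It is generated by an element $u$ with $PY^ju=a$, and $u(1)\equiv a\pmod{f(1)}$.*

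## 8. Comparison of the two modules.

For each $s,s'$, section 2 gives $z\in\mathrm{SL}_n(\mathbb Z)$ and $x=gz$ with $\chi_x=\chi_z=F$. It remains to choose $s$ and $s'$.

Put $M=f(1)$. This number does not depend on $s'$, and it increases by $aNk$ when $s$ increases by $1$. It is prime to $ak$, because
$$M\equiv c(1-\theta)\pmod a,\qquad M\equiv Qa_2\pmod{\omega-1}.$$
Thus $M_0=\gcd(M,aNk)$ is independent of $s$ and divides $N$. If $Q=1$, then $M_0=1$.

When $s'$ increases by $1$, the integer $t$ of (3) increases by $\tau=-aQL(DYP)$. By (8), $\tau\ne0$. Using Dirichlet's theorem, fix $s$ so that
$$M=M_0l,\qquad l\text{ a prime not dividing }aNk\tau.$$

We next compare the determinants
$$\Delta_z=\det(w',zw',\dots,z^{n-1}w'),\qquad\Delta_x=\det(w,xw,\dots,x^{n-1}w).$$
By (3), $\Delta_z=\pm t$. We have $(x-\omega)e=Nw$ and $\det(e,xe,\dots,x^{n-1}e)=\pm N^{n-1}a_1$. Therefore
$$\Delta_x=\pm a_1F(\omega)/N=\pm ka.$$
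All these signs are independent of $s,s'$.

Modulo $N$ we have $x\equiv\omega z$, and (2) gives $w\equiv\omega^2(w'+ie)$ for some integer $i$. Replacing $w'$ by $w'+ie$ replaces $t$ by $t+iM$. Hence
$$\Delta_x\equiv\omega^{2n+n(n-1)/2}\Delta_z\pmod{M_0}.$$
If $n$ is odd, the exponent is a multiple of $n$. As $a\equiv1\pmod{M_0}$, there is then a sign $\sigma$, independent of $s'$, with $ta\equiv\sigma k\pmod{M_0}$. If $n$ is even, then $M_0=1$ and either sign may be used. Since $l\nmid a\tau$, we can now choose $s'$ so that
$$ta\equiv\sigma k\pmod M.\tag{12}$$
In particular $t$ is prime to $M$, and so $t\neq0$.

Put $\Lambda=R/(F)$ and $\Lambda'=R/(f)$. The ring $\Lambda$ consists of the pairs $(i,v)\in\mathbb Z\times\Lambda'$ with $i\equiv v(1)\pmod M$. Identify $E_z$ and $E_x$ with lattices in $\Lambda\otimes\mathbb Q$ by sending $w'$, respectively $w$, to $1$. By (3),
$$E_z/\Lambda\cong R/(t,X-1).$$
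The module $E_x/\Lambda$ has order $|ka|$. It has the quotient $C$, and the kernel is generated by $e$, on which $X$ acts as $\omega$. As $k,a_1,a_2$ are pairwise coprime,
$$E_x/\Lambda\cong R/(k,X-1)\oplus R/(a,X-\theta).$$

Let $y$ be multiplication by the element $(\sigma k/t,\,u)$ of $\Lambda\otimes\mathbb Q$. We check over each $\mathbb Z_p$ that $yE_x=E_z$.

If $p\mid M$, both lattices equal $\Lambda_p$. By (12) and the congruence $u(1)\equiv a\pmod M$, the element $(\sigma k/t,u)$ lies in $\Lambda_p$. Its two components are units, so it is a unit.

If $p\nmid M$, then $\Lambda_p=\mathbb Z_p\times\Lambda_p'$, and both lattices split accordingly. The second component of $E_x/\Lambda$ is killed by $u$ and has the same order as $\Lambda'_p/(u)$. So the two lattices are
$$k^{-1}\mathbb Z_p\times u^{-1}\Lambda_p'\qquad\text{and}\qquad t^{-1}\mathbb Z_p\times\Lambda_p',$$
and $y$ maps the first onto the second.

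Thus $y\in\mathrm{GL}_n(\mathbb Z)$ and $yx=zy$. If $n$ is odd, one of $\pm y$ has determinant $1$.

If $n$ is even, we use the freedom in $\sigma$. With the norm taken from $\Lambda'$ to $\mathbb Z$,
$$\det y=\frac{\sigma k}{t}\,\mathrm{Norm}(u)\,\frac{\Delta_z}{\Delta_x}=\pm\sigma\,\frac{a^{n-2}}{\mathrm{Res}(f,PY^j)},$$
where the sign $\pm$ does not depend on $s'$. A change of $s'$ alters $f$ by a multiple of $PY$, so it leaves the resultant unchanged. Hence one of the two choices of $\sigma$ gives $\det y=1$.

In either case $g=xz^{-1}=[y^{-1},z]$ with $y,z\in\mathrm{SL}_n(\mathbb Z)$.

## 9. The commutators in the group $\mathrm{SL}_n(\mathbb Z)$.

Sections 1 to 8 together prove:

> *For odd $n\ge69$, every element of $\mathrm{SL}_n(\mathbb Z)$ is a commutator. For even $n\ge68$, every element that is not congruent, modulo any integer, to a scalar matrix other than the identity is a commutator.*

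We add four remarks.

1) *For even $n\ge68$, every element is a product of two commutators.* A matrix that fixes a primitive vector satisfies the hypothesis above. Given $g$ and a primitive vector $v$, choose $v'$ such that each of the pairs $v,v'$ and $gv,v'$ is part of a basis. There is $g'\in\mathrm{SL}_n(\mathbb Z)$ carrying the first pair to the second. Then $g'$ fixes $v'$, and $g'^{-1}g$ fixes $v$.

2) *For odd $n\ge69$ and every prime $p$, every element of $\mathrm{SL}_n(\mathbb Z_p)$ is a commutator.* The commutators form a compact set containing the dense subgroup $\mathrm{SL}_n(\mathbb Z)$. This proves, for these $n$, Shalev's conjecture on $\mathrm{SL}_n(\mathbb Z_p)$, special cases of which were proved in [1].

3) *Every element of the union of the groups $\mathrm{SL}_n(\mathbb Z)$, under the usual inclusions, is a commutator.*

4) *The corresponding statement fails for $\mathrm{Sp}_{2m}(\mathbb Z)$ when $m$ is odd.* Suppose that $[y,z]=-1$ in $\mathrm{Sp}_{2m}(\mathbb R)$. By uniqueness of the real Jordan decomposition, the same relation holds for the elliptic parts of $y$ and $z$. These lie in a compact subgroup, hence in a conjugate of $\mathrm U(m)$. Taking complex determinants gives $(-1)^m=1$.

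## Summary

To write $g\in\mathrm{SL}_n(\mathbb Z)$ as a commutator we looked for $z$ conjugate to $gz$. In a suitable linear family of transformations $z$, the characteristic polynomials of $z$ and $gz$ can be given a common value $(X-1)f$, subject only to congruences. The two $\mathbb Z[X]$-modules are then isomorphic if a fixed ideal $(a,X-\theta)$ becomes principal modulo $f$ and one further congruence holds modulo $f(1)$. The first condition was met by means of units obtained from primitive roots, and the second by Dirichlet's theorem.
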